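\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Cancellation of hermitian forms at half the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $R$ be a commutative ring of dimension $d$ with an involution whose fixed locus has dimension $d_0$. We prove that a quadratic module over $R$ containing $g$ hyperbolic planes is cancellative if $2g \geq d$ and $g > \max(d_0,1)$, provided that $R$ is finitely generated over $\Z$ or over an algebraically closed field of characteristic $\neq 2$. The classical bound is $g>d$. We deduce that for odd $r \geq 3$ exactly $(r+1)/2$ summands $S^m \times S^m$ are needed to guarantee cancellation for closed oriented manifolds of dimension $2m \geq 6$ with abelian fundamental group of rank $r$.
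\end{abstract}

\tableofcontents

\section{Introduction}

Let $R$ be a commutative ring of finite dimension $d$ with an involution $a \mapsto \bar a$. We always assume that the fixed ring is Noetherian and that $R$ is finite over it. Let $\mathfrak d$ be the ideal generated by all elements $a - \bar a$ and put $d_0 = \dim R/\mathfrak d$, with $d_0=-1$ if $\mathfrak d = R$. We write $H$ for the hyperbolic plane and call a quadratic module $M$ over $R$ \emph{cancellative} if $M \perp H^k \cong M' \perp H^k$ implies $M \cong M'$.

By the theorem of Bak and Bass (cf. \cite{Ba}, \cite[Chapter IV, \S 3]{B2}), $V \perp H^g$ is cancellative if $g > d$. For projective modules, the corresponding bound of Bass was improved by Vaserstein for finitely generated rings (cf. \cite{SV}, \cite{MMR}) and by Suslin for affine algebras over algebraically closed fields (cf. \cite{S1}). For alternating forms about $d/2$ hyperbolic planes suffice by \cite[Lemma 5.5]{SV}. We show that the Bak--Bass bound is needed only on the fixed locus of the involution, and that the theorems of Vaserstein and Suslin have hermitian analogues at half the dimension (cf. Theorems \ref{Trans} and \ref{Affine}):\\

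\textbf{Theorem.} Let $V$ be any quadratic module over $R$ and let $g \geq 1$ satisfy $g > d_0$. Then $V \perp H^g$ is cancellative in each of the following cases:
\begin{itemize}
\item $2g > d$
\item $2g \geq d$, $g \geq 2$ and $R$ is finitely generated over $\Z$
\item $2g \geq d$, $g \geq 2$ and $R$ is an affine algebra over an algebraically closed field of characteristic $\neq 2$
\end{itemize}
The ring $R$ may be singular, and $V$ need not be projective or non-singular.\\

The second case applies to the cancellation problem for manifolds. By a manifold we mean a closed connected orientable smooth manifold of dimension $2m \geq 6$. Put $S = S^m \times S^m$. Two manifolds $X$ and $Y$ are \emph{stably diffeomorphic} if $X \# kS \cong Y \# kS$ for some $k$. The problem is to decide how many summands $S$ the manifold $X$ must have in order that this forces $X \cong Y$.

For polycyclic-by-finite fundamental groups of Hirsch length $r$, Crowley and Sixt showed that $r+3$ summands suffice (cf. \cite[Theorem 1.1]{CS}). They expected that this bound is not optimal, and they knew no example in which the corresponding algebraic cancellation fails for a form with a hyperbolic summand (cf. \cite[\S 1.2]{CS}). For virtually abelian groups Bass' theorem gives $r+2$, as worked out by Khan for topological $4$-manifolds (cf. \cite{K}). In the other direction, infinite families of stably diffeomorphic manifolds of distinct homotopy types and with fundamental group $\Z$ were found in \cite{CCPS}. Nicholson recently constructed pairs of $4$-manifolds which need arbitrarily many stabilizations, with fundamental groups built from HNN extensions of free groups (cf. \cite{N}). For abelian groups we prove the following (cf. Theorems \ref{Upper} and \ref{Lower}):\\

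\textbf{Theorem.} Let $m \geq 3$.
\begin{itemize}
\item If $\pi_1(X_0)$ is abelian of rank $r$ and $g \geq \max(2,(r+1)/2)$, then every manifold stably diffeomorphic to $X_0 \# gS$ is diffeomorphic to it.
\item Let $g \geq 1$ and $r = 2g+1$. Put $\pi = \Z^r$ if $g$ is even and $\pi = \Z^r \times \Z/4$ if $g$ is odd. There is a manifold $X_0$ with fundamental group $\pi$ such that the manifolds stably diffeomorphic to $X_0 \# gS$ have infinitely many homotopy types.
\end{itemize}

This settles the problem for the class of abelian groups of any odd rank $r \geq 3$, and for the group $\Z^r$ itself if $r = 5, 9, 13, \dots$. For even rank $r \geq 4$ we only obtain that the optimal number is $r/2$ or $r/2+1$. We do not treat non-abelian groups.

Section \ref{2.1} fixes the notation for quadratic modules, Section \ref{2.2} provides the general position arguments, and Section \ref{2.3} explains the passage from quadratic modules to manifolds. The two theorems are proved in Section \ref{3}.

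\section{Preliminaries}

We denote by $A$ the fixed ring of $R$ and by $\tr: R \to A$ the map $a \mapsto a + \bar a$. For a matrix $C$ we put $C^* = \bar C^t$. The group generated by the elementary matrices of size $N$ over a ring $B$ is $E_N(B)$. Our assumptions on $R$ pass to its quotients by ideals which are stable under the involution.

\subsection{Quadratic modules and Eichler transformations}\label{2.1}

Fix $\epsilon = \pm 1$ and a form parameter $\Lambda$. This is an additive subgroup of $R$ which is stable under multiplication by all $a \bar a$ and satisfies
\[
\Lambda_0 := \{a - \epsilon \bar a\} \subset \Lambda \subset \{a \mid a = -\epsilon \bar a\}.
\]
A \emph{quadratic module} is an $R$-module $M$ with a form $\lambda: M \times M \to R$, linear in the second variable, and a map $\mu: M \to R/\Lambda$ such that
\begin{gather*}
\lambda(v,u) = \epsilon \overline{\lambda(u,v)}, \qquad \lambda(u,u) = \mu(u) + \epsilon \overline{\mu(u)},\\
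\mu(au) = a \bar a \mu(u), \qquad \mu(u+v) = \mu(u) + \mu(v) + \lambda(u,v).
\end{gather*}
An element $v$ is \emph{isotropic} if $\mu(v) = 0$ and \emph{unimodular} if $\lambda(M,v) = R$. A \emph{hyperbolic pair} is a pair $(e,f)$ of isotropic elements with $\lambda(e,f)=1$. Its span is a \emph{hyperbolic plane}. This is an orthogonal summand with complement isometric to $e^\perp/Re$. Every isotropic unimodular element is the first member of a hyperbolic pair.

From now on $g \geq 1$, $n = g+1$ and $W = V \perp H_1 \perp \dots \perp H_n$, where $H_i$ is spanned by the hyperbolic pair $(e_i,f_i)$. We write an element of $W$ as
\[
v = z + \sum_{i=1}^n (x_i e_i + y_i f_i), \qquad z \in V, \quad x,y \in R^n.
\]
For $p \in \{e_i,f_i\}$, $u \in H_i^\perp$ and a representative $a$ of $\mu(u)$, the \emph{Eichler transformation}
\[
\tau(p,u,a): v \mapsto v + \lambda(p,v) u - \epsilon\big(\lambda(u,v) + a \lambda(p,v)\big) p
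\]
is an isometry. We let $EU(W)$ be the group generated by these maps and write $v \sim v'$ if $v$ and $v'$ lie in the same orbit. One has
\[
\tau(p,u,a)\tau(p,u',a') = \tau(p,u+u',a+a'+\lambda(u,u')),
\]
so $EU(W)$ is generated by the transformations for which $u$ lies in $V$ or in a single $H_j$. Eichler transformations over a quotient of $R$ lift to $R$. Taking for $u$ a multiple of $e_j$ or $f_j$, one sees that $EU(W)$ contains the following operations, where $b \in R$ and $C \in M_n(R)$:
\begin{itemize}
\item[(E1)] $x_i \mapsto x_i + b x_j$ and $y_j \mapsto y_j - \bar b y_i$, for $i \neq j$
\item[(E2)] $x \mapsto x + (C - \epsilon C^*) y$
\item[(E3)] $y \mapsto y + (C - \epsilon C^*) x$
\end{itemize}

\begin{Lem}\label{One}
If $v$ is isotropic and one of the coordinates $x_i,y_i$ equals $1$, then $v \sim e_1$. If every isotropic unimodular element lies in the orbit of $e_1$, then $EU(W)$ acts transitively on hyperbolic pairs.
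\end{Lem}

\begin{proof}
By (E1) and (E2) we may assume that $x_1=1$. Then $v = e_1 + u + y_1 f_1$ with $u \in H_1^\perp$, and $v = \tau(f_1,\epsilon u,-y_1)(e_1)$. If $(e_1,w)$ is a hyperbolic pair, then $w = f_1 + u + b e_1$ with $u \in H_1^\perp$. The map $\tau(e_1,u,-\epsilon b)$ fixes $e_1$ and sends $f_1$ to $w$.
\end{proof}

Now let $v$ be unimodular. Choose $u \in V$ such that the $x_i$, the $y_i$ and $z_0 = \lambda(u,z)$ generate $R$, and let $a$ represent $\mu(u)$. For $b \in R^n$ and $C \in M_n(R)$, apply the maps $\tau(e_i,-\epsilon \bar b_i u, b_i \bar b_i a)$ for $i = 1,\dots,n$ and then (E2). This leaves $y$ unchanged and replaces $x$ by
\begin{equation}\label{Move}
x(b,C) = x + z_0 b + \big(Q(b) + C - \epsilon C^*\big) y,
\end{equation}
where $Q(b)_{ij} = q_{ij} b_i \bar b_j$ for fixed elements $q_{ij} \in R$.

\subsection{General position}\label{2.2}

The following avoidance lemma is a version of \cite[Theorem 2.1]{GLL}. We include a proof.

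\begin{Lem}\label{Avoid}
Let $T \subset \A^N_A$ be constructible. Assume that
\begin{itemize}
\item[(a)] $\dim T_\p + \dim A/\p < N$ for every prime $\p$ with non-empty fiber $T_\p$;
\item[(b)] for every maximal ideal $\m$, some $A/\m$-rational point of $\A^N$ is not in $T$.
\end{itemize}
Then there is a point of $A^N$ whose associated section does not meet $T$.
\end{Lem}

\begin{proof}
Write $T$ as a finite union of subschemes. Let $\kappa$ bound the total number of irreducible components of their geometric fibers over any point of $\A^j_A$, for the projections to the first $j$ coordinates and $0 \leq j \leq N$. Only finitely many maximal ideals have a residue field with at most $\kappa$ elements, since for each $q \geq 2$ the quotient of $A$ by all $a^q - a$ is Artinian. Let $\mathfrak a$ be their product. By (b) we can prescribe the point modulo $\mathfrak a$ so that it avoids $T$ over these ideals. We then delete the corresponding fibers from $T$.

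Call $\p$ critical if $\dim T_\p + \dim A/\p = N-1$. The set of primes with $\dim T_\p = i$ is constructible. By (a), a critical prime in this set is a generic point of its closure. Hence there are only finitely many critical primes $\p_1,\dots,\p_s$, and we order them so that none contains an earlier one.

For each $i$, at most $\kappa$ values of the first coordinate define a hyperplane which contains a component of $T_{\p_i}$. The image of $\mathfrak a \p_1 \cdots \p_{i-1}$ in the domain $A/\p_i$ is a non-zero ideal and so has more than $\kappa$ elements. By successive corrections we thus find $a_1 \in A$, in the prescribed class modulo $\mathfrak a$, which avoids these values at all critical primes. The part of $T$ with first coordinate $a_1$ satisfies (a) in $\A^{N-1}_A$, and $\kappa$ is still a valid bound for it. After $N$ steps, (a) says that the remaining set is empty.
\end{proof}

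We use the lemma for parameters in $R$, which we write as linear combinations of fixed generators of the $A$-module $R$. Let $K$ be an algebraic closure of the residue field of a prime $\p$ of $A$. Choose an $A$-algebra homomorphism $R \to K$, $a \mapsto a^+$, and put $a^- = (\bar a)^+$. These are the only such homomorphisms. If they differ, they are linearly independent, so that for a parameter $b$ the values $b^+$ and $b^-$ are independent linear forms on the fiber over $K$. Condition (b) will follow from the next lemma.

\begin{Lem}\label{Field}
Let $v$ be unimodular and let $\m$ be a maximal ideal of $A$. Then $x(b,C)$ is unimodular modulo $\m R$ for suitable $b$ and $C$.
\end{Lem}

\begin{proof}
We work over $R/\sqrt{\m R}$, which is a field or a product of two fields. Choose $b$ such that $(x + z_0 b, y)$ is unimodular. Then so is $(x',y)$ for $x' = x(b,0)$. For $\alpha \in GL_n$, the substitution $(x',y) \mapsto ((\alpha^*)^{-1} x', \alpha y)$ preserves the set of operations (E2). We may therefore assume that $y = (y_1,0,\dots,0)^t$. Now (E2) allows us to add any multiple of $y_1$ to $x'_2$ without changing the other entries, and a suitable multiple makes $x'$ unimodular.
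\end{proof}

\subsection{Immersed spheres}\label{2.3}

Let $X$ be a manifold of dimension $2m \geq 6$ with fundamental group $\pi$, and equip $\Z\pi$ with the involution $\gamma \mapsto \gamma^{-1}$. The regular homotopy classes of based immersions $S^m \to X$ with trivial normal bundle form a quadratic module $I(X)$ with $\epsilon = (-1)^m$ and $\Lambda = \Lambda_0$. Here $\lambda$ and $\mu$ count intersections and self-intersections (cf. \cite[Theorem 5.2]{W}, \cite[\S 4.1]{F}).

Let $S^\circ$ be the complement of an open disc in $S$. An embedding $\varphi: S^\circ \to X$ determines a hyperbolic plane $P_\varphi \subset I(X)$. Replacing its image by a disc gives a manifold $X_\varphi$ with $X \cong X_\varphi \# S$.

Conversely, by the Whitney trick every hyperbolic pair in $I(X)$ is represented by two embedded spheres with trivial normal bundles which meet transversally in one point. Hence every hyperbolic plane has the form $P_\varphi$. If the plane is orthogonal to the planes of finitely many given embeddings, the Whitney trick also makes the two spheres disjoint from the cores of those embeddings. After shrinking, $\varphi$ is then disjoint from them. The following argument is adapted from Galatius and Randal-Williams (cf. \cite{GRW}, \cite{F}).

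\begin{Prop}\label{Geometry}
Assume that $I(X) = V \perp H^n$ with $n \geq 3$ and that $EU(I(X))$ acts transitively on hyperbolic pairs. Then all the manifolds $X_\varphi$ are diffeomorphic.
\end{Prop}

\begin{proof}
Join two hyperbolic planes by an edge if they are orthogonal. The planes $H_1,\dots,H_n$ lie in one component of this graph. As $n \geq 3$, the group $EU(I(X))$ is generated by elements each of which fixes some $H_k$. So it preserves this component, and by transitivity the graph is connected.

Given $\varphi$ and $\varphi'$, choose a path $P_\varphi = P_0, \dots, P_l = P_{\varphi'}$ with $l \geq 2$. Put $\varphi_0 = \varphi$ and $\varphi_l = \varphi'$. For $0<j<l$, represent $P_j$ by an embedding $\varphi_j$ which is disjoint from $\varphi_{j-1}$, and also from $\varphi_l$ if $j = l-1$. It remains to treat two disjoint embeddings $\varphi,\varphi'$. Let $Y$ be obtained by replacing both images by discs. Then $X_\varphi \cong Y \# S \cong X_{\varphi'}$.
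\end{proof}

\section{Cancellation of hermitian forms at half the dimension}\label{3}

We begin by listing the results on unimodular rows that we need. The first two statements below are due to Bass (cf. \cite{B1}) and the third to Vaserstein (cf. \cite[\S 18]{SV}; see also \cite{MMR}).

\begin{Thm}\label{Bass}
Let $B$ be a commutative Noetherian ring and $N \geq \dim B + 1$.
\begin{itemize}
\item[(a)] If $(b_1,\dots,b_{N+1})$ is unimodular, then $(b_1 + c_1 b_{N+1},\dots,b_N + c_N b_{N+1})$ is unimodular for some $c_i \in B$.
\item[(b)] If $N \geq \dim B + 2$, then $E_N(B)$ is transitive on unimodular rows of length $N$.
\item[(c)] The same transitivity holds if $N \geq 3$ and $B$ is finitely generated over $\Z$.
\end{itemize}
\end{Thm}

The next statements are due to Suslin (cf. \cite{S2}, \cite{S3} and \cite{S1} respectively). The last assertion is implicit in \cite{S1} and is stated for reduced algebras in \cite[Theorem 3.1]{Sy}. The general case follows because unimodular rows which agree modulo nilpotents lie in the same elementary orbit.

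\begin{Thm}\label{Suslin}
Let $B$ be a commutative ring and let $b = (b_1,\dots,b_N)$ be unimodular.
\begin{itemize}
\item[(a)] If $(N-1)!$ divides $k \geq 1$, then $(b_1^k,b_2,\dots,b_N)$ is a row of an invertible matrix.
\item[(b)] If $N \geq 3$, then $E_N(B)$ is normal in $GL_N(B)$.
\item[(c)] Let $B$ be an affine algebra over an algebraically closed field and let $N \geq \max(\dim B+1,4)$. Then $b$ is a row of an invertible matrix. For every $l \geq 1$, the $E_N(B)$-orbit of $b$ contains a row with an $l$-th power in a prescribed position.
\end{itemize}
\end{Thm}

Our induction starts from the classical range, which we prove in the form we need.

\begin{Lem}\label{Classical}
If $g > d$, then $v \sim e_1$ for every isotropic unimodular $v \in W$.
\end{Lem}

\begin{proof}
Let $T$ be the closed subset of the space of parameters $(b,C)$ over which $x(b,C)$ is not unimodular. On a geometric fiber it is the union of the sets $x(b,C)^+=0$ and $x(b,C)^-=0$. By symmetry we consider the first.

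If $y_j^+ \neq 0$ for some $j$, then by varying the entries $C_{ij}$ with $i \neq j$ we can give arbitrary values to the corresponding $n-1$ entries of $x(b,C)^+$. If $y^+=0$, the equation is $x^+ + z_0^+ b^+ = 0$. Since $v$ is unimodular, it either has no solution or determines $b^+$.

So the fibers of $T$ have codimension at least $g > d$. By Lemmas \ref{Avoid} and \ref{Field} we may assume that $x$ is unimodular. Now use (E1), Theorem \ref{Bass}(b) and Lemma \ref{One}.
\end{proof}

To go beyond this range we move $v$ until the zero set of one coordinate is disjoint from its conjugate. Along that zero set the unitary group of $H^g$ acts like a general linear group of size $2g$.

\begin{Lem}\label{Split}
Let $v$ be isotropic and unimodular. Assume that $Ry_n + R\bar y_n = R$ and that $B = R/Ry_n$ has dimension $<2g$. Let $\rho(v)$ be the row $(x_1,y_1,\dots,x_g,y_g)$ over $B$.
\begin{itemize}
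\item[(a)] Using $EU(W)$ we can arrange that $z=0$ without changing $y_n$.
\item[(b)] If $z=0$, then $\rho(v)$ is unimodular. It can be replaced by any row in its $E_{2g}(B)$-orbit without changing $z$ and $y_n$.
\item[(c)] If $E_{2g}(B)$ is transitive on unimodular rows, then $v \sim e_1$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $v'$ be the component of $v$ in $H_n^\perp$. We have
\[
0 = \lambda(v,v) = \lambda(v',v') + \bar x_n y_n + \epsilon \bar y_n x_n,
\]
and $\bar y_n$ is a unit in $B$. So modulo $y_n$ the element $x_n$ lies in the ideal $\lambda(H_n^\perp,v')$. Hence $(\rho(v),z_0)$ is unimodular over $B$ for some $z_0 = \lambda(u,z)$ with $u \in V$.

Choose $\theta \in R$ with $\theta \equiv 1$ and $\bar\theta \equiv 0$ modulo $y_n$. Consider the operations (E1)--(E3) on $H_1 \perp \dots \perp H_g$ with a single non-zero parameter, of the form $b\theta$ or $\bar b \bar\theta$. Modulo $y_n$ they give all elementary operations on $\rho(v)$. This proves (b).

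For (a), let $p \in \{e_i,f_i\}$ with $i \leq g$, let $w \in V$, and let $a$ represent $\mu(w)$. Modulo $y_n$, the map $\tau(p,\bar\theta w,\theta\bar\theta a)$ fixes $z$ and adds $-\epsilon\lambda(w,z)$ to the coefficient of $p$. By Theorem \ref{Bass}(a) we can thus make $\rho(v)$ unimodular. Modulo $y_n$, the map $\tau(p,\theta w,\theta\bar\theta a)$ fixes $\rho(v)$ and adds $\lambda(p,v)w$ to $z$. So we can arrange that $z \in y_n V$. Finally a map $\tau(e_n,w,a)$ makes $z$ zero.

For (c), use (a) and (b) to obtain $y_1 \equiv 1$ modulo $y_n$. Then (E1) gives $y_1 = 1$, and Lemma \ref{One} applies.
\end{proof}

\begin{Prop}\label{Normal}
Assume that $g > d_0$ and $2g \geq d$. Then the orbit of every isotropic unimodular $v \in W$ contains an element for which $y_n$ is a non-zero divisor and $Ry_n + R\bar y_n = R$. If $2g > d$, then $v \sim e_1$.
\end{Prop}

\begin{proof}
The first assertion implies the second by Lemma \ref{Split}(c) and Theorem \ref{Bass}(b). We use induction on $d$. By Lemma \ref{Classical} we may assume that $d \geq g$. Call a prime $\mathfrak q$ of $R$ top-dimensional if $\dim R/\mathfrak q = d$. Such a prime is not maximal and does not contain $\mathfrak d$.

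\emph{Step 1: we normalize $v$ along a hypersurface.}
Let $\Sigma$ be a finite set of maximal ideals, stable under the involution, such that every associated prime of $R$ lies in one of them. There is an element $a \in \bigcap \Sigma$ such that $\delta = a - \bar a$ lies in no top-dimensional prime. Indeed, for each conjugate pair $\{\mathfrak q,\bar{\mathfrak q}\}$ of such primes choose $a'$ with $a' - \bar a' \notin \mathfrak q$. Choose also $a'' \notin \mathfrak q \cup \bar{\mathfrak q}$ in all other top-dimensional primes and in $\bigcap\Sigma$. Then take for $a$ the sum of the elements $a' a'' \bar a''$.

Similarly, choose $s \in A$ which lies in a top-dimensional prime exactly when $2$ does not. Put
\[
c = 1 + s a \delta^2, \qquad \omega = \tr(c) = 2 + s\tr(a)\delta^2, \qquad \phi = \omega\delta^2 \in A.
\]
We have $c - \bar c = s\delta^3$. A prime containing $c$ and $\bar c$ would contain $s\delta$ and hence $1$, so $Rc + R\bar c = R$. Since $\tr(a) \equiv \delta$ modulo $2$, the elements $\omega$ and $\phi$ lie in no top-dimensional prime. So $\dim R/R\phi < d \leq 2g$, and by induction we may assume that $x_1 \equiv 1$ modulo $\phi$. As $\phi \in \bigcap\Sigma$, the element $x_1$ lies in no minimal prime.

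\emph{Step 2: general position off the hypersurface.}
With parameters $b,C,\nu,l$ in $\phi R$, we apply \eqref{Move}, then $x_n \mapsto x_n + \nu x_1$, and then $x_i \mapsto x_i + l_i x_n$ for $i \leq g$. Let $T$ be the part of the parameter space over $\operatorname{Spec} A[1/\phi]$ on which the resulting coordinates satisfy
\begin{equation}\label{Bad}
x_i^+ = x_i^- = 0 \quad (1 \leq i \leq g), \qquad x_n^+ = \epsilon x_n^-.
\end{equation}
We check the assumptions of Lemma \ref{Avoid}. Condition (b) follows from Lemma \ref{Field}: once $x$ is unimodular modulo $\m$, take $\nu=0$ and choose $l$ so that $(x_1,\dots,x_g)$ becomes unimodular modulo $\m$.

For (a), fix $\p \not\ni \phi$. As $\delta^+ \neq 0$, the two homomorphisms $R \to K$ differ. We split $T_\p$ according to the final value of $x_n^+$.

On the part where $x_n^+ \neq 0$ we also have $x_n^- \neq 0$, so $l^+$ and $l^-$ are determined by $b,C,\nu$. This part has codimension at least $2g$. If $\dim A/\p = 2g$, then $\p$ is minimal, and the original $x_1$ has $x_1^+ \neq 0$. Taking $b=C=0$ and varying $\nu^+$ shows that the last equation in \eqref{Bad} is then a non-trivial condition on $b,C,\nu$. So in this case the codimension is at least $2g+1$.

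On the part where $x_n^+=0$, the whole vector $x$ vanishes under both homomorphisms, and hence so does $x(b,C)$. Put $\Gamma = C^+ - \epsilon (C^-)^t$, which ranges over all of $M_n(K)$. In terms of the original coordinates the equations are
\begin{align*}
x^+ + z_0^+ b^+ + (Q(b)^+ + \Gamma) y^+ &= 0,\\
x^- + z_0^- b^- + (Q(b)^- - \epsilon\Gamma^t) y^- &= 0.
\end{align*}
If $y^+$ and $y^-$ are non-zero, the linear map $\Gamma \mapsto (\Gamma y^+, \Gamma^t y^-)$ has rank $2n-1$. If $y^+=0$, the first equation has no solution or determines $b^+$. The second then imposes $n$ conditions on $\Gamma$ if $y^- \neq 0$, and otherwise has no solution or determines $b^-$. The case $y^-=0$ is symmetric. So this part has codimension at least $2n-1 = 2g+1$.

By Lemma \ref{Avoid} we may now assume that \eqref{Bad} fails over every $\p \not\ni \phi$. We still have $x_1 \equiv 1$ modulo $\phi$.

\emph{Step 3: we adjust $y_n$.}
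By (E3) we can add to $y_n$ any element of the $A$-module
\[
J = Rx_1 + \dots + Rx_g + \Lambda_0 x_n
\]
without changing $x$. For $h \in R$ we have
\[
\tr\big((h - \epsilon\bar h)x_n\big) = (h - \epsilon \bar h)(x_n - \epsilon \bar x_n).
\]
If a prime $\p \not\ni \phi$ contained the ideal $\tr(J)$, the independence of the two homomorphisms would therefore give \eqref{Bad}. Hence $\phi^k = \tr(j)$ for some $k \geq 0$ and $j \in J$.

Since $x_1$ is a unit modulo $\phi^{k+1}$, we can first arrange that $y_n = c + \phi^{k+1}h$ for some $h \in R$. Then we subtract $\phi\tr(h)j$ and obtain
\[
y_n \equiv c \pmod{\phi}, \qquad y_n + \bar y_n = \omega.
\]
A prime containing $y_n$ and $\bar y_n$ would contain $\omega$, hence $\phi$, hence $c$ and $\bar c$, which is impossible. Finally $y_n \equiv 1$ modulo $\delta$. So $y_n$ lies in no member of $\Sigma$ and is a non-zero divisor.
\end{proof}

\begin{Thm}\label{Trans}
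Let $g \geq 1$ and $g > d_0$. Assume that $2g>d$, or that $2g \geq d$, $g \geq 2$ and $R$ is finitely generated over $\Z$. Then $EU(V \perp H^{g+1})$ acts transitively on hyperbolic pairs, and $V \perp H^g$ is cancellative.
\end{Thm}

\begin{proof}
By Proposition \ref{Normal} we can apply Lemma \ref{Split} with $\dim B \leq d-1$. Theorem \ref{Bass}(b) or (c) and Lemma \ref{One} then give the transitivity. So the complement of any hyperbolic plane in $V \perp H^{g+1}$ is isometric to $V \perp H^g$. As $V$ is arbitrary, we can cancel hyperbolic planes one at a time.
\end{proof}

\begin{Rem}
The condition $2g>d$ cannot be weakened for general rings. Let $B$ be the coordinate ring of the real sphere $S^{2g}$ and let the involution exchange the factors of $R = B \times B$. Non-singular quadratic modules over $R$ correspond to projective $B$-modules, and $H^g$ corresponds to $B^{2g}$. The tangent bundle shows that $H^g$ is not cancellative.
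\end{Rem}

For affine algebras of dimension $2g$ the row $\rho(v)$ need not be elementary. We make one coordinate of $v$ a $2g$-th power instead. The last part of the next proof is a hermitian version of Suslin's observation that $(c^N,b_1,\dots,b_N)$ is completable if $(b_1,\dots,b_N)$ is completable modulo $c$ (cf. \cite{S2}).

\begin{Thm}\label{Affine}
Let $R$ be an affine algebra over an algebraically closed field of characteristic $\neq 2$. If $g \geq 2$, $g > d_0$ and $2g \geq d$, then $V \perp H^g$ is cancellative.
\end{Thm}

\begin{proof}
Since $2$ is invertible, $\mu$ is determined by $\lambda$. Let $v \in W$ be isotropic and unimodular. We must show that $v^\perp/Rv \cong V \perp H^g$. By Proposition \ref{Normal} and Lemma \ref{Split}(a) we may assume that $z=0$, that $y_n$ is a non-zero divisor and that $Ry_n + R\bar y_n = R$. In particular we may assume that $V=0$. Put $N=2g$.

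By Theorem \ref{Suslin}(c) and Lemma \ref{Split}(b) we can arrange that $y_1 \equiv c_0^N$ modulo $y_n$ for some $c_0 \in R$. Over each associated prime choose a maximal ideal not containing $y_n$. Choose $\theta$ in all these ideals with $\theta \equiv 1$ and $\bar\theta \equiv 0$ modulo $y_n$. Put
\[
s = \tr(\theta(c_0-1)), \qquad c = 1 + s\theta(\theta - \bar\theta)^2.
\]
Then $c \equiv c_0$ modulo $y_n$, and $c$ is a non-zero divisor. Moreover $Rc + R\bar c = R$, because $c - \bar c = s(\theta-\bar\theta)^3$. By (E1) we obtain $y_1 = c^N$. We renumber the planes so that $y_n = c^N$.

Let $R' = R[1/c\bar c]$. For $w \in H^n$ let $w' \in H^g = R^N$ be its component orthogonal to $H_n$. The map
\[
v^\perp \to H^g \otimes R', \qquad w \mapsto w' - c^{-N}\lambda(e_n,w)v'
\]
kills $v$ and preserves $\lambda$, since it is the projection of $w - c^{-N}\lambda(e_n,w)v \in e_n^\perp$. It identifies the non-singular module $v^\perp/Rv$ with a self-dual $R$-submodule $L$ such that $R'L = H^g \otimes R'$.

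Let $\hat R$ be the $c$-adic completion of $R$. There $\bar c$ is a unit, so the equation $\lambda(v,w)=0$ can be solved for the $e_n$-coordinate of $w$. Hence
\[
L \otimes \hat R = \hat R^N + c^{-N} \hat R v'.
\]
By Lemma \ref{Split}(b), $v'$ is unimodular modulo $c$. Since $\dim R/Rc < N$, Theorem \ref{Suslin}(c) completes it to an invertible matrix modulo $c$. This lifts to $\beta \in GL_N(\hat R)$ with first column $v'$. Therefore
\[
L \otimes \hat R = \beta \diag(c^{-N},1,\dots,1)\hat R^N = \gamma\, c^{-1}\hat R^N,
\]
where $\gamma = \beta \diag(c^{1-N},c,\dots,c)\beta^{-1}$. By Whitehead's lemma and Theorem \ref{Suslin}(b), we have $\gamma \in E_N(\hat R[1/c])$.

The submodule $L_0 = (\bar c/c)H^g$ is isometric to $H^g$, and $L_0 \otimes \hat R = c^{-1}\hat R^N$. Since $c$ and $\bar c$ are comaximal, the map $a \mapsto (a,\bar a)$ from $R'$ to $\hat R[1/c]^2$ has dense image. So every elementary matrix over $\hat R[1/c]$ is a limit of operations (E1)--(E3) with parameters in $R'$. As $GL_N(\hat R)$ is open, there is an isometry $\sigma$ of $H^g \otimes R'$ with $\gamma^{-1}\sigma \in GL_N(\hat R)$.

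The self-dual modules $L$ and $\sigma L_0$ now agree at all maximal ideals containing $c$. By duality they agree at those containing $\bar c$, and they clearly agree at the remaining ones. So $L = \sigma L_0 \cong H^g$.
\end{proof}

\begin{Thm}\label{Upper}
Let $X_0$ be a manifold whose fundamental group $\pi$ is abelian of rank $r$, and let $g \geq \max(2,(r+1)/2)$. Then every manifold stably diffeomorphic to $X_0 \# gS$ is diffeomorphic to it.
\end{Thm}

\begin{proof}
The ring $R = \Z\pi$ is finitely generated of dimension $d = r+1$. We have $d_0=1$, as $R/\mathfrak d = \Z[\pi/\pi^2]$. It suffices to cancel one summand, so let $X = X_0 \# (g+1)S \cong Y \# S$. Then $I(X) = V \perp H^{g+1}$ for some $V$, and both $X_0 \# gS$ and $Y$ have the form $X_\varphi$. Apply Theorem \ref{Trans} and Proposition \ref{Geometry}.
\end{proof}

We turn to the lower bound. For the rest of the paper let $n = g+1 \geq 2$ and $r = 2n-1$. Let $\pi = \Z^r$ if $n$ is odd and $\pi = \Z^r \times \Z/4$ if $n$ is even, and put $R = \Z\pi$ and $V=0$. Every component $\mathbb T$ of the character group of $\pi$ is an $r$-torus. Elements of $R$ are functions on $\mathbb T$, and the involution becomes complex conjugation. As in \cite{N}, we distinguish forms by means of the positive and negative parts of the associated hermitian bundles.

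Let $\kappa=1$ if $\epsilon=1$ and $\kappa = i$ if $\epsilon=-1$. For $v = (x,y) \in H^n$ put $p_\pm = x \pm \kappa y: \mathbb T \to \C^n$. Up to a non-zero constant, $\lambda(v,v)$ equals $|p_+|^2 - |p_-|^2$. So if $v$ is isotropic and unimodular, then $p_+$ and $p_-$ map $\mathbb T$ to $\C^n \setminus 0 \simeq S^r$. We define
\[
\deg_{\mathbb T}(v) = \deg p_+ + \deg p_-, \qquad \|v\| = \max_{\mathbb T} |\deg_{\mathbb T}(v)|.
\]

\begin{Lem}\label{Degree}
The number $\|v\|$ is invariant under isometries of $(H^n,\lambda)$, under automorphisms of $\pi$, and under $(x,y) \mapsto (x,-y)$.
\end{Lem}

\begin{proof}
Only the first claim needs proof. An isometry $\sigma$ defines a map $\mathbb T \to U(n,n)$, which is homotopic to a map $(\sigma_+,\sigma_-)$ into $U(n) \times U(n)$. The generator of $H^r(S^r)$ pulls back to $U(n)$ as the restriction of a primitive class $\xi \in H^r(GL(\C))$, namely the suspension of the $n$-th Chern class up to sign. The K\"unneth formula for $U(n) \times S^r$ gives
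\[
\deg(\sigma_\pm p_\pm) = \deg p_\pm + \langle \sigma_\pm^*\xi,[\mathbb T]\rangle.
\]
As $\xi$ is primitive, $\deg_{\mathbb T}(\sigma v) - \deg_{\mathbb T}(v) = \langle \sigma^*\xi,[\mathbb T]\rangle$. Now $\sigma$ is an invertible matrix over $\C[\Z^r]$, and $SK_1(\C[\Z^r])=0$ by the Bass--Heller--Swan theorem (cf. \cite[Chapter XII]{B1}). So $\sigma: \mathbb T \to GL(\C)$ is homotopic to a map into $GL_1(\C)$. Since $r \geq 3$, it follows that $\sigma^*\xi=0$.
\end{proof}

\begin{Lem}\label{Row}
There is $u \in R^n$ such that $u_1,\bar u_1,\dots,u_n,\bar u_n$ generate $R$ and such that $u: \mathbb T \to \C^n \setminus 0$ has degree $\pm 8$ on some component $\mathbb T$.
\end{Lem}

\begin{proof}
Let $t=t_1,t_2,\dots,t_r$ be a basis of $\Z^r$ and put $s = t + t^{-1}$. Let $\zeta$ be a primitive $15$th root of unity and let $\Psi(s) = s^4 - s^3 - 4s^2 + 4s + 1$ be the minimal polynomial of $\zeta + \zeta^{-1}$. The ideal $I = (\Psi(s),t_2-1,\dots,t_r-1)$ is stable under the involution, and $R/I$ is $\Z[\zeta]$ or $\Z[\zeta][\Z/4]$.

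If $n$ is odd, put $\eta = s(s^2-2)$. If $n$ is even, put $\eta = s(s^2-2)(ht + h^{-1}t^{-1})$, where $h$ generates $\Z/4$. Under every homomorphism $R/I \to \C$, both $\eta$ and $\delta = t - t^{-1}$ become products of roots of unity and of numbers $1-\zeta'$ with $\zeta'$ of order $15$ or $30$. These are algebraic units, so $\eta$ and $\delta$ are units modulo $I$.

Define elements of $A$ by
\[
a_1 = \eta\Psi(s), \qquad a_j = \tr(t(t_j-1)) \quad (2 \leq j \leq r).
\]
Since $a_j \equiv \delta(t_j-1)$ modulo $I^2$ for $j \geq 2$, these elements generate $I/I^2$. By Nakayama's lemma there is $q \in 1+I$ with $qI \subset (a_1,\dots,a_r)$. Multiply $q$ by an element of $R\delta \cap (1+I)$, and multiply the result by its conjugate. We may thus assume that $q \in A \cap R\delta$. Set
\[
u_1 = 1 - 2q + tqa_1, \qquad u_j = q(a_{2j-2} + t a_{2j-1}) \quad (2 \leq j \leq n).
\]
Suppose that a prime contains all $u_j$ and $\bar u_j$. As $u_1 \equiv 1$ modulo $q$, it contains neither $q$ nor $\delta$. From $u_j - \bar u_j = \delta q a_{2j-1}$ we see that it contains all $a_j$, and hence $I$. But $u_1 \equiv -1$ modulo $I$, a contradiction.

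Let $\mathbb T$ be the whole character group if $n$ is odd, and the component $h=i$ if $n$ is even. Write $t_j = e^{i\vartheta_j}$. The same reasoning shows that $u$ takes a value in the ray $\mathbb R_{<0} \times 0$ exactly at the zeros of $I$. These are the eight points where $t$ is a primitive $15$th root of unity and $t_2=\dots=t_r=1$.

At these points $q=1$, and the matrix $(\partial a_j/\partial\vartheta_k)$ is diagonal. Its first entry is $-2\sin\vartheta_1 \cdot \eta\Psi'(s)$ and the others are $-2\sin\vartheta_1$. So the Jacobian determinant of $(\operatorname{Im} u_1, \operatorname{Re} u_2, \operatorname{Im} u_2,\dots,\operatorname{Im} u_n)$ equals
\[
(-2)^r (\sin\vartheta_1)^{n+r}\, \eta\, \Psi'(s).
\]
The roots of $\Psi$ are approximately $1.83$, $1.34$, $-0.21$ and $-1.96$. At these roots both $\Psi'(s)$ and $s(s^2-2)$ have the signs $+,-,+,-$. If $n$ is odd, then $n+r$ is even. If $n$ is even, then $n+r$ is odd and the last factor of $\eta$ equals $-2\sin\vartheta_1$. In both cases the eight determinants are non-zero and have the same sign.
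\end{proof}

\begin{Thm}\label{Lower}
For $\epsilon = \pm 1$ and any form parameter, there are infinitely many pairwise non-isometric quadratic modules $M$ over $\Z\pi$ with $M \perp H \cong H^{g+1}$. For every $m \geq 3$ there is a manifold $X_0$ of dimension $2m$ with fundamental group $\pi$ such that the manifolds $Y$ with $Y \# S \cong X_0 \# (g+1)S$ have infinitely many homotopy types.
\end{Thm}

\begin{proof}
Let $k$ be a positive multiple of $(n-1)!$. With $u$ as in Lemma \ref{Row}, put $x = (u_1^k,u_2,\dots,u_n)^t$, and let $J$ be the ideal generated by the entries of $x$. Over $R/J$ the row $\bar u^t$ is unimodular, so $\bar x^t$ is completable by Theorem \ref{Suslin}(a). Hence there are $y_0,w \in R^n$ such that, modulo $J$, the column $y_0$ is unimodular, $\bar x^t y_0 \equiv 0$ and $\bar x^t w \equiv 1$. Put
\[
y = (y_0 w^t - w y_0^t)\bar x.
\]
Then $\bar x^t y = 0$ and $y \equiv y_0$ modulo $J$. So $v_k = (x,y)$ is isotropic and unimodular. On each torus $y$ is pointwise orthogonal to $x$, so $p_+$ and $p_-$ are homotopic to $x$. It follows that
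\[
\|v_k\| = 2k \max_{\mathbb T}|\deg u| > 0.
\]

Choose a hyperbolic pair with first member $v_k$. Let $P_k$ be its span and put $M_k = P_k^\perp$. Suppose that $(M_k,\lambda)$ and $(M_l,\lambda)$ are isometric up to sign and an automorphism of $\pi$. Apply that automorphism, and if necessary $(x,y) \mapsto (x,-y)$, to $v_l$. Adding the hyperbolic planes, we obtain an isometry of $(H^n,\lambda)$ which sends the result to $v_k$. By Lemma \ref{Degree} we get $k=l$. In particular, the first assertion holds.

Now let $\epsilon = (-1)^m$ and $\Lambda = \Lambda_0$. Let $X_0$ be the boundary of a smooth regular neighborhood in $\mathbb R^{2m+1}$ of a finite $2$-complex with fundamental group $\pi$. Then $\pi_1(X_0) = \pi$. Since $m \geq 3$, every class in $H_m(X_0;R)$ bounds in the neighborhood. So the equivariant intersection form of $X_0$ is zero.

Put $X = X_0 \# nS$. Represent $P_k \subset H^n \subset I(X)$ by an embedding $\varphi_k$ as in Section \ref{2.3}, and let $Y_k = X_{\varphi_k}$. Then $Y_k \# S \cong X$ and
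\[
H_m(Y_k;R) \cong H_m(X_0;R) \perp M_k.
\]
So $M_k$ is the intersection form of $Y_k$ modulo its radical. Up to sign and automorphisms of $\pi$, this form is a homotopy invariant. Hence the manifolds $Y_k$ are pairwise not homotopy equivalent.
\end{proof}

Finally, none of the forms $M_k$ is isometric to $H^g$, since $\|e_1\|=0$. This remains true over $\Z[\pi \times \Z]$, as one sees by sending the new generator to $1$. The construction above therefore also shows that $r/2-1$ summands do not suffice for abelian groups of even rank $r \geq 4$, whereas $r/2+1$ summands suffice by Theorem \ref{Upper}. We do not know whether $r/2$ summands are enough.

\begin{thebibliography}{CCPS}

\bibitem[Ba]{Ba} A. Bak, \emph{On modules with quadratic forms}, in: Algebraic K-theory and its geometric applications, Lecture Notes in Math. 108, Springer, 1969.

\bibitem[B1]{B1} H. Bass, \emph{Algebraic K-theory}, Benjamin, 1968.

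\bibitem[B2]{B2} H. Bass, \emph{Unitary algebraic K-theory}, in: Algebraic K-theory III, Lecture Notes in Math. 343, Springer, 1973.

\bibitem[CCPS]{CCPS} A. Conway, D. Crowley, M. Powell and J. Sixt, \emph{Stably diffeomorphic manifolds and the realisation of modified surgery obstructions}, arXiv:2109.05632.

\bibitem[CS]{CS} D. Crowley and J. Sixt, \emph{Stably diffeomorphic manifolds and $l_{2q+1}(\Z[\pi])$}, Forum Math. 23 (2011); arXiv:0808.2008.

\bibitem[F]{F} N. Friedrich, \emph{Homological stability of automorphism groups of quadratic modules and manifolds}, Doc. Math. 22 (2017); arXiv:1612.04584.

\bibitem[GLL]{GLL} O. Gabber, Q. Liu and D. Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. 164 (2015).

\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018); arXiv:1403.2334.

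\bibitem[K]{K} Q. Khan, \emph{Cancellation for 4-manifolds with virtually abelian fundamental group}, Topology Appl. 220 (2017); arXiv:1606.05968.

\bibitem[MMR]{MMR} N. Mohan Kumar, M. P. Murthy and A. Roy, \emph{A cancellation theorem for projective modules over finitely generated rings}, in: Algebraic geometry and commutative algebra, Vol. I, Kinokuniya, 1988.

\bibitem[N]{N} J. Nicholson, \emph{Stably free modules and stabilisation depth of 2-complexes and 4-manifolds}, arXiv:2612.17812.

\bibitem[S1]{S1} A. A. Suslin, \emph{A cancellation theorem for projective modules over algebras}, Dokl. Akad. Nauk SSSR 236 (1977).

\bibitem[S2]{S2} A. A. Suslin, \emph{On stably free modules}, Math. USSR-Sb. 31 (1977), 479--491.

\bibitem[S3]{S3} A. A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR-Izv. 11 (1977).

\bibitem[SV]{SV} A. A. Suslin and L. N. Vaserstein, \emph{Serre's problem on projective modules over polynomial rings, and algebraic K-theory}, Math. USSR-Izv. 10 (1976), 937--1001.

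\bibitem[Sy]{Sy} T. Syed, \emph{Symplectic orbits of unimodular rows}, arXiv preprint, 2020.

\bibitem[W]{W} C. T. C. Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.

\end{thebibliography}

\end{document}
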